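\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Scal}{{\mathscr S}}
\newcommand{\Tcal}{{\mathscr T}}
\newcommand{\Ucal}{{\mathscr U}}
\newcommand{\Ical}{{\mathscr I}}
\newcommand{\Ocal}{{\mathscr O}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\hh}{\hat h}
\newcommand{\hG}{h_{\rm Gr}}
\newcommand{\Grass}{{\mathbf G}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ve}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\square$\medskip}

\title{The Bogomolov conjecture\\ for algebraic cycles over function fields}
\author{Claude}
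\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We work over the function field $K=\C(B)$ of a projective variety $B\subset\PP^M$ of dimension $b\geq 1$. Consider a family of homologically trivial cycles $Z_s$, of any codimension, on smooth projective varieties $X_s$, parametrized by a smooth variety $S$ over $K$. For $s\in S(\Kbar)$, the cycle $Z_s$ has a height $\hh(s)\geq 0$ in the sense of Beilinson \cite{Be} and Bloch \cite{Bl}. This height depends only on the Abel--Jacobi invariant, and it is defined for every admissible normal function $\nu$ on a smooth model $\pi:\Scal\to B$ of $S$ (see \S 3). In this generality, we prove the {\it Bogomolov conjecture}:

\begin{thm}\label{main}
Let $S(\ve):=\{s\in S(\Kbar)\mid \hh(s)\leq\ve\}$. The following are equivalent:
\begin{itemize}
\item[(a)] $S(\ve)$ is Zariski dense in $S$ for every $\ve>0$;
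\item[(b)] $S(0)$ is Zariski dense in $S$;
\item[(c)] $S$ is special.
\end{itemize}
\end{thm}

Special varieties are defined in \ref{special}. On a special $S$, the normal function is the sum of a flat one, an isotrivial one, and a section of an abelian scheme of relative dimension at most $\dim S$. Thus abelian schemes are the only non-trivial source of small points, whatever the codimension of the cycles.

This has a uniform version with no exceptional set. Let $T_s$ be the {\it transcendental part} of $\nu$ at $s$: we take the smallest variation of Hodge structure which carries the specialized normal function up to a flat summand, and remove its factors of abelian type (see \ref{transcendental}). It is zero if $Z_s$ is algebraically trivial. If it is not zero, then its Griffiths height $\hG(T_s)$, which generalizes the stable Faltings height, is positive.

\begin{thm}\label{gap}
Let $\nu$ be an admissible normal function on a smooth complex variety $\Scal$. There is $c>0$ such that
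$$\hh(s)\geq c\,\hG(T_s)$$
for every function field $K$ and every $s\in\Scal(\Kbar)$.
\end{thm}

For cycles in projective space, $c$ depends only on the degrees and on the ambient dimension (Corollary \ref{bounded degree}). For example, if a curve of genus $g\geq 3$ over $\Kbar$ has Zariski dense monodromy, then the height of its Ceresa cycle is either zero or at least $c(g)$ times the Faltings height. On an open subset, the estimate holds for a whole lattice of cycles at once:

\begin{thm}\label{regulator}
Let $V$ be a variation without abelian part on $\Scal$, and let $\nu_1,\dots,\nu_r$ be admissible normal functions in $V$ such that $(\nu_1,\dots,\nu_r)$ spans $V^r$. There are $c>0$ and a dense Zariski open $\Ucal\subset\Scal$ such that
$$\hh_{a_1\nu_1+\dots+a_r\nu_r}(s)\geq c\,(a_1^2+\dots+a_r^2)\,\hG(s^*V)$$
for every $K$, every $s\in\Ucal(\Kbar)$ and every $a\in\Q^r$.
\end{thm}

In particular, the $\nu_i$ remain linearly independent at all points of $\Ucal(\Kbar)$ where the Hodge structure is not locally constant.

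The classical case of Theorem \ref{main} is that of a subvariety of an abelian variety with the N\'eron--Tate height. Over number fields, this is the theorem of Ullmo \cite{Ul} and Zhang \cite{Zh1}. Over function fields, Gubler \cite{Gu} proved it for abelian varieties with a totally degenerate place. After work of Yamaki (see \cite{Ya}) and of Gao and Habegger \cite{GH}, it was settled by Cantat, Gao, Habegger and Xie \cite{CGHX} in characteristic $0$ and by Xie and Yuan \cite{XY} in general; see \cite{LLY} for uniform versions. If the abelian variety moves with $s$, then Theorem \ref{main} gives analogues over $K$ of the relative Bogomolov conjecture \cite{DGH2} and of Zhang's conjecture on small specializations \cite{Zh2} (Corollary \ref{relative}).

In higher codimension, the closest results are those of Gao and Zhang \cite{GZ1}. They prove a height inequality over number fields for the Ceresa and Gross--Schoen cycles on an open subset of the moduli space of curves, and they ask for an extension to arbitrary families. Theorems \ref{gap} and \ref{regulator} provide such an extension over complex function fields. We do not obtain it over number fields, where our only result is an explicit class of curves lying in their open subset (Corollary \ref{Ceresa}). The method does not apply in positive characteristic, and our constants are not effective.

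Intermediate Jacobians are in general not algebraic, so the equidistribution theorems of \cite{Zh1} and \cite{Gu} are not available. As in \cite{GH} and \cite{CGHX}, we use the Betti form instead. The proof has two steps. The first is a height inequality for an arbitrary normal function whose Betti form is positive at one point. In \cite{DGH1} and \cite{GZ1}, inequalities of this kind come from the multiplication maps of an abelian scheme; here we use multiplier ideals and only need growth estimates at the boundary. The second step shows that the Betti form can degenerate only along abelian factors and along fibres of the period map. It rests on the mixed Ax--Schanuel theorem, following Gao \cite{Ga} and Gao--Zhang \cite{GZ1}, \cite{GZ2} (see Remark \ref{credit}).

Normal functions are reviewed in \S 2 and their heights in \S 3. The two steps are carried out in \S 4 and \S 5. In \S 6, we deduce the three theorems and give applications.

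\vspace{3mm}
\centerline{\it Terminology}
\vspace{1mm}

Varieties are integral and quasi-projective, and they are defined over $\C$ unless we say otherwise. The letter $\Omega$ is reserved for non-empty open sets in the Euclidean topology. A dominant morphism $q:\Scal\to Q$ from a smooth variety is {\it regular at} $x$ if $q(x)$ is a smooth point of $Q$ and $dq_x$ is onto. We set $dd^c:=\frac{i}{2\pi}\partial\bar\partial$. A function field always comes with a fixed embedding $B\subset\PP^M$, and $\mathbf c$ denotes the Fubini--Study form. The letter $C$ stands for positive constants which may change from line to line.

\section{Normal functions}

In this section, $\Scal$ is a smooth variety. We introduce the Betti form of a normal function, list the results from Hodge theory which we use, and define the span.

\begin{art}\rm\label{variations}
By a {\it variation}, we mean a variation $V$ of $\Q$-Hodge structures of weight $-1$ on $\Scal$ which has a lattice and is equipped with a polarization $\psi$. A rational or real Hodge structure of weight $-1$ is of {\it abelian type} if only the types $(-1,0)$ and $(0,-1)$ occur. Variations of abelian type correspond to abelian schemes up to isogeny. The largest subvariation of $V$ of abelian type is its {\it abelian part}. By Galois descent, its formation commutes with generically finite dominant pull-back.
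\end{art}

\begin{art}\rm\label{normal functions}
An {\it admissible normal function} $\nu$ in $V$ is an extension
$$0\longrightarrow V\longrightarrow E\stackrel{\rm pr}{\longrightarrow}\Q(0)\longrightarrow 0$$
of admissible variations of mixed Hodge structure. A family of homologically trivial cycles of codimension $p$ in a smooth projective family $f$ defines such a $\nu$ in $R^{2p-1}f_*\Q(p)$ (see \cite{Sa}). Admissibility is preserved by pull-back.

As $V_\R\to V_\C/F^0$ is bijective, there is a unique real vector $e(x)\in F^0E_x$ with ${\rm pr}(e(x))=1$. In a local trivialization of $E$, the smooth map $e$ is the {\it Betti map}. The value $\nu(x)$ is a torsion point of the intermediate Jacobian if and only if $e(x)$ is rational. We set
$$\eta:=\nabla e,\qquad \omega:=\psi(\eta\wedge\eta).$$
Then $\eta$ is a closed $1$-form with values in $V_\R$ which is additive in $\nu$ and represents the extension class in $H^1(\Scal,V)$. Hence $\omega$ is closed and its class is rational. For a tangent vector $\xi$ of type $(1,0)$, we have $\eta(\xi)\in F^{-1}$ by transversality, and $\eta(\bar\xi)\in F^0$ since $F^0E$ is holomorphic. As $\eta$ is real, we get
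\begin{equation}\label{horizontal}
\eta(\xi)\in V^{-1,0},\qquad \eta(\bar\xi)\in V^{0,-1}.
\end{equation}
With the appropriate sign of $\psi$, it follows that $\omega$ is a semipositive $(1,1)$-form whose kernel is the complex subspace $\ker\eta$. It is the {\it Betti form} (see \cite{Ha}, Theorem 13.1). We call $\nu$ {\it flat} if $\eta=0$. Torsion normal functions and constant ones are flat.

An orthogonal decomposition $V=V'\oplus V''$ gives normal functions $\nu',\nu''$ with $E'=E/V''$ and $E''=E/V'$. We then have $\eta=\eta'+\eta''$ and $\omega=\omega'+\omega''$.

For $\nu_1,\dots,\nu_r$ in $V$ and $a\in\R^r$, we set $\eta_a:=\sum a_i\eta_i$ and $\omega_a:=\psi(\eta_a\wedge\eta_a)$. Again $\omega_a$ is semipositive with kernel $\ker\eta_a$, and we call it a Betti form as well. It is a real linear combination of the Betti forms of the $\nu_i+\nu_j$.
\end{art}

\begin{art}\rm\label{facts}
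Let $G$ be the identity component of the Zariski closure of the monodromy group of $E$. We use the following theorems.
\begin{itemize}
\item[(a)] The image of $G$ in ${\rm GL}(V_x)$ is semisimple (\cite{Del}, 4.2).
\item[(b)] The monodromy invariants of an admissible variation of mixed Hodge structure form a constant subvariation (\cite{SZ}, \cite{An}). In particular, the Hodge filtration is locally constant if the monodromy is finite.
\item[(c)] The Mumford--Tate group $P$ of $E_x$ is locally constant and maximal outside a set which is locally a countable union of proper complex analytic subsets. At the remaining points, called {\it Hodge generic}, $G$ is a normal subgroup of $P$ (\cite{An}, \S\S 4--5).
\item[(d)] The period map of $E$ is a dominant algebraic morphism $q:\Scal\to Q$ followed by a closed analytic embedding (\cite{BBT}). We call $q$ the {\it period map} of $\nu$. Along its fibres, the Hodge filtration of $E$ is locally constant, and hence so is $e$.
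\item[(e)] For every $m\geq 1$, the locus where $\nu(x)$ is $m$-torsion with respect to a given lattice is Zariski closed (\cite{BP1}).
\end{itemize}
\end{art}

We identify $v\in V_x$ with the automorphism $w\mapsto w+{\rm pr}(w)v$ of $E_x$. The {\it span} of $\nu$ is the rational subspace $U:=G\cap V_x$. It is stable under monodromy, so we view it as a local subsystem of $V$. It does not change under generically finite dominant pull-back. We say that $\nu$ {\it spans} $V$ if $U=V$.

\begin{lem}\label{span}
The span $U$ is a subvariation of $V$. It is the smallest rational local subsystem such that $\eta$ has values in $U_\R$. If $V$ has finite monodromy, then $U$ is of abelian type.
\end{lem}

\proof By \ref{facts}(c), $U$ is stable under $P$. So it is a sub-Hodge structure at the Hodge generic points, and hence everywhere. The group $G$ acts on $E/U$ through $G/U$, which is semisimple by \ref{facts}(a). Therefore the monodromy invariants of $E/U$ map onto $\Q(0)$. By \ref{facts}(b), they contain a flat real section of $F^0$ over $1$, and by uniqueness this is $e \bmod U_\R$. Thus $\eta$ has values in $U_\R$. Conversely, if $\eta$ has values in $U'_\R$, then $G$ fixes $e(x)\bmod U'_\R$, which forces $U\subset U'$.

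For the last claim, we may assume that $V$ is constant, by \ref{facts}(b). The monodromy of $E$ then consists of the translations by the periods of $\eta$. These span $U$, and they lie in the fixed subspace $V^{-1,0}\oplus V^{0,-1}$ by \eqref{horizontal}. \qed

\begin{art}\rm\label{transcendental}
The {\it transcendental part} $T$ of $\nu$ is the orthogonal complement in $U$ of the abelian part of $U$. Every morphism from $T$ to a variation of abelian type is zero. The projection of $\nu$ to $T$ spans $T$, so Lemma \ref{span} shows that $T$ has infinite monodromy unless $T=0$. An algebraically trivial cycle comes, after a finite base change, from a divisor of degree $0$ on a curve, and so it has $T=0$.

If $V$ is simple with ${\rm End}(V)=\Q$, then $(\nu_1,\dots,\nu_r)$ spans $V^r$ if and only if no non-trivial rational combination of the $\nu_i$ is flat. This explains the hypothesis of Theorem \ref{regulator}.
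\end{art}

\section{Global heights}

We now attach heights to semipositive forms on $\Scal$ and explain how they reduce to integrals over curves.

\begin{art}\rm\label{heights}
A point $s\in\Scal(\Kbar)$ is given by a smooth variety $B'$ with a generically finite dominant morphism $\rho:B'\to B$ and a morphism $s:B'\to\Scal$. For a closed semipositive $(1,1)$-form $\alpha$ on $\Scal$, we define
$$h_\alpha(s):=\frac{1}{\deg\rho}\int_{B'}s^*\alpha\wedge\rho^*\mathbf c^{\,b-1}.$$
This does not depend on the choice of $B'$. If a dominant morphism $\pi:\Scal\to B$ with generic fibre $S$ is given, then $S(\Kbar)$ consists of the points with $\pi\circ s=\rho$.

Let $\Grass$ be the Grassmannian of linear subspaces of codimension $b-1$ in $\PP^M$, with its unitarily invariant probability measure. For general $t\in\Grass$, Bertini's theorem shows that $B_t:=B\cap t$ and $B'_t:=\rho^{-1}(B_t)$ are irreducible curves and that $B'_t\to B_t$ has degree $\deg\rho$. So $s$ restricts to a point $s_t$ over the algebraic closure of $\C(B_t)$. Crofton's formula gives
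\begin{equation}\label{Crofton}
h_\alpha(s)=\int_\Grass h_\alpha(s_t)\,dt.
\end{equation}
\end{art}

\begin{art}\rm\label{canonical height}
The {\it canonical height} of $\nu$ is $\hh=\hh_\nu:=h_\omega$. It is finite by the results of \S 4. For a section of an abelian scheme, it is the N\'eron--Tate height up to a constant factor (see \cite{CGHX}).

To compare it with the height of cycles, let $b=1$ and let $j$ be the inclusion of $B'$ into its smooth compactification. The form $s^*\eta$ is closed and square integrable. By Zucker's theorem \cite{Zu}, $\int_{B'}s^*\omega$ is the self-intersection, with respect to $\psi$, of the class of $s^*\nu$ in $H^1(j_*s^*V)$. Poincar\'e duality on this group is Beilinson's definition of the height pairing over function fields (\cite{Be}, \S 1). We always polarize cohomology by means of the Lefschetz decomposition for the hyperplane class $L$. For a primitive cycle $Z$ of codimension $p$ on a variety of dimension $n$, the height is then $(-1)^p\langle Z,L^{n+1-2p}Z\rangle$.
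\end{art}

\begin{art}\rm\label{Griffiths height}
Let $\theta$ be the Higgs field of $V$. The {\it Griffiths form}
$$\gamma_V:=\frac{i}{2\pi}{\rm tr}(\theta\wedge\theta^*)$$
is the curvature of $\bigotimes_p\det F^pV$ for the Hodge metric. It is closed, semipositive and additive on orthogonal sums. Near a normal crossings boundary, it is bounded by a multiple of the Poincar\'e metric, because period maps decrease distances (see \cite{Sch}).

The {\it Griffiths height} of a variation $W$ on $B'$ is
$$\hG(W):=\frac{1}{\deg\rho}\int_{B'}\gamma_W\wedge\rho^*\mathbf c^{\,b-1}.$$
For $W$ of abelian type, this is the stable Faltings height $h_{\rm Fal}$. If $\hG(W)=0$, then the Hodge metric is flat and so the monodromy is finite. We write $T_s$ for the transcendental part of $s^*\nu$. By \ref{transcendental}, we have $\hG(T_s)>0$ whenever $T_s\neq 0$.
\end{art}

\section{The height inequality}

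The aim of this section is to turn positivity of a Betti form at one point into a lower bound for the height on a Zariski open set. Let $X$ be a smooth projective variety of dimension $n\geq 1$ with a K\"ahler form $\kappa$ and a very ample line bundle $H$. Let $D$ be a reduced simple normal crossings divisor with canonical section $s_D$, and let $X^\circ:=X\setminus D$. We fix smooth metrics on $H$, $K_X$ and $O(D)$.

\begin{art}\rm\label{tame}
Let $\alpha$ be a smooth closed semipositive $(1,1)$-form on $X^\circ$. If it has {\it finite mass}, i.e. $\int\alpha\wedge\kappa^{n-1}<\infty$, then its extension by zero is a closed positive current $\tilde\alpha$ on $X$ by the Skoda--El Mir theorem. We call $\alpha$ {\it tame} if it has finite mass, if the class $[\tilde\alpha]$ lies in ${\rm NS}(X)_\R$, and if
\begin{equation}\label{moderate}
\alpha\leq C\,\|s_D\|^{-2k}\kappa
\end{equation}
for some integer $k\geq 1$.
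\end{art}

\begin{lem}\label{Betti is tame}
Every Betti form on $X^\circ$ is tame.
\end{lem}

\proof By linearity, it is enough to treat the form $\omega$ of one normal function. Finiteness of the mass and \eqref{moderate} are local on $X$, and they may be checked after extracting roots of the local equations $z_j$ of $D$. So we work on a polydisc with unipotent monodromy. There, $\omega$ has a potential which extends to a plurisubharmonic function on the whole polydisc, by a theorem of Brosnan and Pearlstein (\cite{BP2}, \S 1.2). Hence the mass is finite.

We say that a function is {\it moderate} if it is bounded by a power of $\prod|z_j|^{-1}$ times a constant. By admissibility, $F^0E$ extends to a subbundle of Deligne's canonical extension $\overline E$, and this subbundle has a holomorphic section $f$ with ${\rm pr}(f)=1$ (see \cite{Ka}). On a product of sectors, we choose a flat real section $e_0$ with ${\rm pr}(e_0)=1$. In a frame of $\overline V$, the coordinates of $f-e_0$ and of the logarithmic form $\nabla f$ are moderate. By the norm estimates of \cite{CKS}, Theorem 5.21, so are their Hodge norms. The vector $e-e_0$ is real and congruent to $f-e_0$ modulo $F^0V$, so $\|e-e_0\|\leq 2\|f-e_0\|$. Therefore the section $g:=e-f$ of $F^0V$ has moderate norm. By \eqref{horizontal}, we have
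$$\eta(\xi)=(\nabla_\xi f)^{-1,0}+\theta(\xi)\,g^{0,-1}$$
for each holomorphic coordinate vector field $\xi$. Since $\|\theta(\xi)\|$ is moderate by \ref{Griffiths height}, we obtain \eqref{moderate}.

Finally, the restriction of $[\tilde\omega]$ to $X^\circ$ is rational, and the kernel of $H^2(X,\R)\to H^2(X^\circ,\R)$ is spanned by the components of $D$. So $[\tilde\omega]$ is a real combination of these components plus a rational class. The latter is of type $(1,1)$ and hence algebraic. \qed

\begin{thm}\label{inequality}
Let $\alpha$ be as in \ref{tame}, and let $\Gamma$ range over the closed curves in $X$ which are not contained in $D$.
\begin{itemize}
\item[(a)] If $\alpha$ has finite mass, then $\int_{\Gamma\cap X^\circ}\alpha\leq C\deg_H\Gamma$ for all $\Gamma$.
\item[(b)] If $\alpha$ is tame and positive definite at some point, then there are $\ve>0$ and a proper closed subset $Z$ of $X$ with $\int_{\Gamma\cap X^\circ}\alpha\geq\ve\deg_H\Gamma$ for all $\Gamma\not\subset Z$.
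\end{itemize}
\end{thm}

\proof The local potentials of $\tilde\alpha$ are plurisubharmonic, and smooth outside $D$. Hence $\tilde\alpha$ pulls back to a positive measure $\mu$ on the normalization of $\Gamma$, and
\begin{equation}\label{mass}
[\tilde\alpha]\cdot\Gamma=\int_{\Gamma\cap X^\circ}\alpha+\sum_{y}\mu(\{y\}),
\end{equation}
where $y$ runs through the points over $D$. This proves (a). For (b), we have to bound the atoms in \eqref{mass}. We do this with an auxiliary section.

{\it Step 1: Many square integrable sections.} Since $[\tilde\alpha]\in{\rm NS}(X)_\R$, there are line bundles $L_m$, $m\geq 1$, such that the classes $c_1(L_m)-m[\tilde\alpha]$ are ample and form a bounded set. We represent them by K\"ahler forms $\kappa_m$. Then $L_m$ has a singular metric with curvature $m\tilde\alpha+\kappa_m$, which is smooth on $X^\circ$. Let $\Ical_m$ be its multiplier ideal.

Let $\alpha$ be positive definite at $x_0$, with maximal ideal $\mathfrak m$. There is a function $u$ with support near $x_0$, smooth outside $x_0$ and equal to $\log|z-x_0|^2$ close to $x_0$, such that $\tilde\alpha+\delta\, dd^cu\geq 0$ for some $\delta>0$. If we add $m\delta u$ to the weight of the metric, then the curvature is still $\geq\kappa_m$, and the multiplier ideal becomes $\Ical_m\mathfrak m^{l}$ with $l=\lfloor\delta m\rfloor-n+1$ for large $m$. By Nadel's vanishing theorem (see \cite{Dem}), the space
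$$R_m:=H^0(X,K_X\otimes L_m\otimes\Ical_m)$$
maps onto $\Ocal_X/\mathfrak m^l$. So $\dim R_m\geq C^{-1}m^n$ for large $m$.

{\it Step 2: Subtracting an ample class.} We choose a smooth divisor $H_0\in|H|$ which contains none of the countably many associated points of the sheaves $\Ocal_X/\Ical_m$. As $c_1(L_m)=O(m)$, we have
$$h^0(H_0,K_X\otimes L_m\otimes H^{-i})\leq Cm^{n-1}\qquad(i\geq 0).$$
Thus vanishing to order $j$ along $H_0$ imposes at most $Cjm^{n-1}$ conditions on $R_m$. Hence there is $\delta'>0$ such that, for large $m$ and $j:=\lfloor\delta'm\rfloor$, some non-zero element of $R_m$ has the form $\sigma s_{H_0}^j$. The section $s_{H_0}$ is not a zero divisor modulo $\Ical_m$. Therefore $\sigma$ is a section of $K_X\otimes L_m\otimes H^{-j}\otimes\Ical_m$, which means that $\int\|\sigma\|^2\kappa^n<\infty$.

{\it Step 3: A pointwise bound.} For $x\in X^\circ$, consider a coordinate ball around $x$ of radius $r=r_0\|s_D(x)\|^k$, where $r_0>0$ is small and independent of $x$. On this ball, $\|s_D\|\geq\frac12\|s_D(x)\|$, and so $\alpha\leq Cr^{-2}\kappa$ by \eqref{moderate}. It follows that
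$$\log\|\sigma(z)\|^2+C_m r^{-2}|z-x|^2$$
is plurisubharmonic there, with $C_m$ independent of $x$. The mean value inequality for its exponential gives $\|\sigma(x)\|^2\leq C'_mr^{-2n}$. Hence the section $\tau:=\sigma s_D^{nk}$ has bounded norm on $X^\circ$. Note that the exponent $nk$ does not depend on $m$.

{\it Step 4: Restriction to curves.} Let $Z$ be the zero set of $\tau$ and let $\Gamma\not\subset Z$. Locally, boundedness of the norm means $\log|\tau|^2\leq m\varphi+O(1)$ for a potential $\varphi$ of $\tilde\alpha$. Comparing Lelong numbers on the normalization of $\Gamma$, we get ${\rm ord}_y(\tau)\geq m\,\mu(\{y\})$ at every point $y$ over $D$. So
$$m\sum_y\mu(\{y\})\leq{\rm div}(\tau)\cdot\Gamma=\bigl(m[\tilde\alpha]+[\kappa_m]+K_X+nkD-jH\bigr)\cdot\Gamma.$$
Together with \eqref{mass}, this yields
$$m\int_{\Gamma\cap X^\circ}\alpha\ \geq\ \bigl(jH-[\kappa_m]-K_X-nkD\bigr)\cdot\Gamma\ \geq\ (j-C)\deg_H\Gamma,$$
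where $C$ is independent of $m$ and $\Gamma$. It remains to fix $m$ with $j>C$. \qed

\begin{rem}\rm
Steps 1 and 2 are familiar from Demailly's treatment of big line bundles \cite{Dem}. In pluripotential theory, a current of positive non-pluripolar volume is known to be less singular than some K\"ahler current (see \cite{DX}). That would give (b) outside a pluripolar set. We use \eqref{moderate} to make the exceptional set algebraic.
\end{rem}

\begin{cor}\label{descent}
Let $q:\Scal\to Q$ be a dominant morphism from a smooth variety. Let $\omega$ be a Betti form on $\Scal$, and let $\gamma$ be a finite sum of Betti forms, Griffiths forms and pull-backs of Fubini--Study forms by morphisms. Suppose that $\omega$ and $\gamma$ vanish on the general fibre of $q$, and that the hermitian form $\omega$ has rank $\geq\dim Q$ at some point. Then there are $\ve>0$ and a dense Zariski open $\Ucal\subset\Scal$ such that $h_\omega(s)\geq\ve h_\gamma(s)$ for every $K$ and every $s\in\Ucal(\Kbar)$.
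\end{cor}

\proof We may assume $\dim Q\geq 1$. We replace $Q$ by a model of the algebraic closure of $\C(Q)$ in $\C(\Scal)$. After shrinking, we get a smooth surjective morphism $q:\Ucal\to Q$ with connected fibres onto a smooth variety, and a closed subvariety $\Tcal\subset\Ucal$ which is finite and \'etale over $Q$. By semipositivity, the vertical vectors lie in the kernels of $\omega$ and $\gamma$. As these forms are closed, they are pull-backs of forms on $Q$. In particular, $\omega|_\Tcal$ is positive definite at some point.

On a normal crossings compactification of $\Tcal$, the form $\omega|_\Tcal$ is tame and $\gamma|_\Tcal$ has finite mass, by Lemma \ref{Betti is tame} and \ref{Griffiths height}. After shrinking $Q$ once more, Theorem \ref{inequality} gives $\int_\Gamma\omega\geq\ve\int_\Gamma\gamma$ for every curve $\Gamma$ mapping to $\Tcal$. If $\Gamma$ maps to $\Ucal$, then passing to $\Gamma\times_Q\Tcal\to\Tcal$ multiplies both integrals by the degree of $\Tcal\to Q$. So the inequality holds for such $\Gamma$ too, and we conclude by \eqref{Crofton}. \qed

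\section{The structure theorem}

To apply Corollary \ref{descent}, we have to know the kernel of the Betti form. We determine it from the Zariski closure of a general fibre of the Betti map. Throughout this section, the Zariski closure of the monodromy group of $E$ is assumed to be connected. This can be achieved by a finite \'etale cover of $\Scal$.

\begin{art}\rm\label{AS}
We use the {\it Ax--Schanuel theorem} of Gao--Klingler (\cite{GK}, Theorem 1.1 and the paragraph following it) and Chiu \cite{Ch} in this form. Let $E$ be an admissible graded-polarized integral variation of mixed Hodge structure on a smooth variety $Y$, with connected algebraic monodromy group $N$ at $x$. Near $x$, the map $y\mapsto F_y^\bullet$ takes values in the orbit $\check D:=N(\C)\cdot F^\bullet_x$ in the flag variety of $E_{x,\C}$. Let $\Lambda$ be a connected complex submanifold of a small neighbourhood of $x$ which is Zariski dense in $Y$. If the image of $\Lambda$ lies in a constructible subset $\Sigma\subset\check D$, then
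$$\dim Y-\dim\Lambda\ \geq\ \dim\check D-\dim\Sigma.$$
\end{art}

\begin{prop}\label{leaf}
Suppose that $\nu$ spans $V$. Let $\phi:V_\R\to W$ be a morphism of real variations of Hodge structure, and set $\eta_\phi:=\phi\circ\eta$. Let $\Omega\subset\Scal$ be open and let $\Xi$ be a countable union of proper closed subvarieties of $\Scal$. Then there is a connected complex submanifold $\Lambda\subset\Omega$ with tangent spaces $\ker\eta_\phi$, and a point $x\in\Lambda\setminus\Xi$ at which the Zariski closure $Y$ of $\Lambda$ is smooth, with the following properties. Let $N$ be the connected algebraic monodromy group of $E$ on $Y^{\rm reg}$, and let $[N,V_x]$ be the subspace generated by all $nv-v$.
\begin{itemize}
\item[(a)] The subspaces $[N,V_x]\subset N\cap V_x$ are the fibres of subvariations $[N,V]\subset V''$ of $V$ on $\Scal$. The span of $\nu|_{Y^{\rm reg}}$ is $V''|_{Y^{\rm reg}}$.
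\item[(b)] We have $\eta_\phi(T_xY)=\phi(V''_{x,\R})$. In particular, $\phi(V''_\R)$ is of abelian type.
\end{itemize}
\end{prop}

\proof We shrink $\Omega$ to a ball on which $\eta_\phi$ has constant rank, and trivialize $E$ on it. Let $x_0\in\Omega\setminus\Xi$ be Hodge generic. Let $\Lambda$ be the connected component through $x_0$ of the set $\{y\mid\phi(e(y)-e(x_0))=0\}$. It is a submanifold whose tangent spaces $\ker\eta_\phi$ are complex by \eqref{horizontal}, so it is a complex submanifold. The points of $\Lambda$ which lie in $\Xi$, or are not Hodge generic, or are singular on $Y$, form a countable union of proper analytic subsets. We choose $x\in\Lambda$ outside of them and shrink $\Lambda$ around $x$.

The point $x$ is Hodge generic for $Y^{\rm reg}$ as well. By \ref{facts}(c), $N$ is normal in the Mumford--Tate group $P$ of $E_x$, and $P\supset G\supset V_x$. The commutator of $n\in N$ and $v\in V_x$ is $nv-v$, so $[N,V_x]\subset N\cap V_x$. Both subspaces are rational and stable under $P$, which contains the monodromy group of $\Scal$. This proves (a).

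For (b), we apply \ref{AS} on $Y^{\rm reg}$. Let $I:=\ker\phi_\C\subset V_{x,\C}$. It is stable under $N$, because $\phi$ is flat. For $y\in\Lambda$, we have $e(x)-e(y)\in I$. So $\Lambda$ maps into
$$\Sigma:=\{F\in\check D\mid e(x)\in F^0+I\}.$$
The vector group $V''_{x,\C}\subset N(\C)$ acts on $\check D$. For $F\in\Sigma$ and $v\in V''_{x,\C}$, we have $vF\in\Sigma$ if and only if $e(x)-v\in F^0+I$, that is, if and only if
$$v\in J_F:=V''_{x,\C}\cap\bigl((F^0\cap V_{x,\C})+I\bigr).$$
By equivariance, the codimension $d$ of $J_F$ in $V''_{x,\C}$ is the same for all $F\in\check D$. For $F=F_x$, strictness of $\phi$ gives $J_F=\{v\mid\phi(v)\in F^0W_x\}$. Since $\phi(V''_{x,\R})$ is a Hodge structure of weight $-1$, we find
$$2d=\dim_\R\phi(V''_{x,\R}).$$
The non-empty fibres of the action map $V''_{x,\C}\times\Sigma\to\check D$ have dimension $\dim J_F$. Hence $\dim\check D-\dim\Sigma\geq d$, and \ref{AS} yields $\dim Y-\dim\Lambda\geq d$.

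The kernel of $\eta_\phi$ on $T_xY$ is $T_x\Lambda$, so $\eta_\phi(T_xY)$ has real dimension at least $2d$. By Lemma \ref{span}, it is contained in $\phi(V''_{x,\R})$, and so the two spaces are equal. By \eqref{horizontal}, the first one lies in $W^{-1,0}\oplus W^{0,-1}$. \qed

\begin{thm}\label{structure}
Let $\nu$ be any admissible normal function in $V$, and let $\Omega$ and $\Xi$ be as above. There are an orthogonal decomposition $V=V_0\oplus V'\oplus V''$, a connected complex submanifold $\Lambda\subset\Omega$ with tangent spaces $\ker\eta$, and a point $x\in\Lambda\setminus\Xi$ at which the Zariski closure $Y$ of $\Lambda$ is smooth, such that:
\begin{itemize}
\item[(a)] $\nu_0$ is flat and $V''$ is of abelian type;
\item[(b)] $\eta''(T_xY)=V''_{x,\R}$;
\item[(c)] the period map $q:\Scal\to Q$ of $\nu'$ is regular at $x$, and $\ker dq_x=\ker\eta'_x=T_xY$.
\end{itemize}
In particular, $\omega'$ vanishes on the fibres of $q$ and has rank $\dim Q$ at $x$.
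\end{thm}

\proof Let $V_0$ be the orthogonal complement of the span. By Lemma \ref{span}, $\nu_0$ is flat and we may assume that $\nu$ spans $V$. There are only countably many subvariations of $V$. So we may enlarge $\Xi$ such that the period maps of all projections of $\nu$ are regular outside $\Xi$. We apply Proposition \ref{leaf} with $\phi={\rm id}$ and set $V':=(V'')^\perp$. This gives (a) and (b).

The group $N$ acts trivially on $V/V''$, because $[N,V]\subset V''$. It also fixes $e'(x)$, because $\eta'$ vanishes on $Y^{\rm reg}$. Hence it acts trivially on $E'=E/V''$. By \ref{facts}(b), $q$ is constant on $Y$, and so
$$T_xY\subset\ker dq_x\subset\ker\eta'_x.$$
Conversely, let $\xi\in\ker\eta'_x$ be a real tangent vector. By (b), there is $\xi_1\in T_xY$ with $\eta''(\xi_1)=\eta''(\xi)$. Then $\xi-\xi_1\in\ker\eta_x=T_x\Lambda\subset T_xY$, which proves (c). \qed

\begin{rem}\rm\label{credit}
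Theorem \ref{structure} is a variant of the formula for the Betti rank due to Gao \cite{Ga} for abelian schemes and to Gao and Zhang \cite{GZ1}, \cite{GZ2} in general. The use of Ax--Schanuel is theirs. We gave a direct proof because we need real quotients $\phi$ and the fact that $V''$ is of abelian type. The principle behind this fact, that transversality makes intersections atypical in higher level, is due to Baldi, Klingler and Ullmo \cite{BKU} for Hodge loci; see also \cite{KT} for the torsion locus of the Ceresa normal function.
\end{rem}

\section{The Bogomolov conjecture}

We combine the height inequality with the structure theorem to prove the results stated in \S 1, and then turn to their consequences. Until Corollary \ref{relative}, we fix a dominant morphism $\pi:\Scal\to B$ with generic fibre $S$.

\begin{art}\rm\label{special}
A normal function with period map $q:\Scal\to Q$ is {\it isotrivial} if $(\pi,q):\Scal\to B\times Q$ is dominant. This means that its moduli over $K$ form the constant variety $Q_K$.

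We call $S$ {\it special} if, after a finite \'etale cover of $\Scal$, there is an orthogonal decomposition $V=V_0\oplus V'\oplus V''$ such that $\nu_0$ is flat, $V''$ is of abelian type, and
\begin{equation}\label{submersion}
(d\pi,dq,\eta''):T_x\Scal\longrightarrow T_{\pi(x)}B\oplus T_{q(x)}Q\oplus V''_{x,\R}
\end{equation}
is onto at some point $x$ where $\pi$ and the period map $q$ of $\nu'$ are regular. Then $\nu'$ is isotrivial and $\rk V''\leq 2\dim S$. A closed subvariety of $S$ is called special if this holds for the restriction of $\nu$ to the smooth locus of its closure in $\Scal$.

For a subvariety of an abelian variety which is the sum of a torsion point, a constant subvariety and an abelian subvariety, the three summands correspond to $\nu_0$, $\nu'$ and $\nu''$.
\end{art}

\begin{lem}\label{curve base}
Let $b=1$ and suppose that $\ker\eta\subset\ker d\pi$ on some $\Omega\subset\Scal$. Then $S(\ve)$ is not Zariski dense for some $\ve>0$.
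\end{lem}

\proof We may pass to a finite \'etale cover and apply Theorem \ref{structure}. We choose $\Xi$ such that, for each of the countably many possible $q$, the map $(\pi,q)$ has its generic rank outside $\Xi$. By hypothesis, $\pi$ is constant on $\Lambda$ and hence on $Y$. So $\ker dq_x\subset\ker d\pi_x$, and therefore $(\pi,q)$ and $q$ have the same generic rank. Thus $\pi^*\mathbf c$ vanishes on the general fibre of $q$. By Corollary \ref{descent}, we have
$$\hh(s)\geq h_{\omega'}(s)\geq\ve\, h_{\pi^*\mathbf c}(s)=\ve\deg B$$
for all $s\in S(\Kbar)$ in a dense open subset. \qed

\noindent{\bf Proof of Theorem \ref{main}: } Clearly (b) implies (a). Both conditions are unaffected by finite \'etale covers.

{\it (c) implies (b).} By \eqref{submersion}, the map $(\pi,q,e'')$ is a submersion on a ball $\Omega$ around $x$. So the points $y\in\Omega$ with rational $e''(y)$ are dense in $\Omega$. Take such a $y$, and let $m$ be the order of $\nu''(y)$. By \ref{facts}(e), the set of $z\in q^{-1}(q(y))$ for which $\nu''(z)$ is $m$-torsion is Zariski closed. The Betti map $e$ is locally constant on this set. Near $y$, the set coincides with the fibre of $(q,e'')$, which is a manifold submersive over $B$. Hence its irreducible component through $y$ dominates $B$, and all $\Kbar$-points of the generic fibre of this component have height $0$. The union of these components is Zariski dense in $\Scal$, which proves (b).

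{\it (a) implies (c).} We may assume that the monodromy is as in \S 5. We choose $\Omega$ such that $\pi$ is regular on $\Omega$ and such that $\eta$ and $(\eta,d\pi)$ have constant rank there. Then $d\pi(\ker\eta)$ is a complex subbundle of $\pi^*TB$ on $\Omega$. We claim that
\begin{equation}\label{transversal}
d\pi(\ker\eta)=\pi^*TB\quad\text{on }\Omega.
\end{equation}
Granting this, we apply Theorem \ref{structure}. The map $\eta'':T_xY\to V''_{x,\R}$ is onto, and its kernel $\ker\eta_x$ maps onto $T_{\pi(x)}B$. Since $T_xY=\ker dq_x$ and $dq_x$ is onto, \eqref{submersion} is onto. So $S$ is special.

It remains to prove \eqref{transversal}. For $b=1$, this is Lemma \ref{curve base}. Let $b\geq 2$ and suppose that the claim is false. For general $t\in\Grass$, the preimage $\Scal_t:=\pi^{-1}(B_t)$ is a smooth variety by Bertini's theorem. Let $S_t$ be its generic fibre over $B_t$. We choose $x\in\Omega$ and $t_0\in\Grass$ meeting $B$ transversally at $\pi(x)$ such that the tangent line of $B_{t_0}$ is not contained in $d\pi(\ker\eta_x)$. For $t$ near $t_0$, we then have $\ker(\eta|_{\Scal_t})\subset\ker d\pi$ on a non-empty open subset of $\Scal_t$. By Lemma \ref{curve base}, condition (a) fails for $S_t$ for all $t$ in a set of positive measure.

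On the other hand, (a) gives points $s_i\in S(\Kbar)$ with $\hh(s_i)\leq 2^{-i}$ such that every tail of the sequence is Zariski dense. Indeed, on an affine open subset of $S$, we can choose them in consecutive finite blocks such that no non-zero function of degree $\leq m$ vanishes on the $m$-th block. By \eqref{Crofton}, we have $\sum_i\hh(s_{i,t})<\infty$ for almost all $t$.

The varieties and all the $s_i$ are defined over a countable algebraically closed field $k_0\subset\C$. The incidence variety $\{(y,t)\mid\pi(y)\in t\}$ is a Grassmann bundle over $\Scal$. The preimages in it of the closures of the $s_i$ are irreducible and dominate $\Grass$, and every tail of them is dense. The same density therefore holds in the generic fibre over $\Grass$, and it is preserved by field extension. So, if $t$ is generic over $k_0$, then every tail of $(s_{i,t})$ is dense in $S_t$. Hence (a) holds for $S_t$ for almost all $t$. This contradiction proves \eqref{transversal}. \qed

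\begin{thm}\label{finiteness}
The Zariski closure $S^{\rm sp}$ of $S(0)$ is a finite union of special subvarieties, it contains every special subvariety, and
$$\inf\{\hh(s)\mid s\in(S\setminus S^{\rm sp})(\Kbar)\}>0.$$
\end{thm}

\proof The closure of $S(\ve)$ is independent of $\ve>0$ for small $\ve$, as $S$ is noetherian. Each of its components satisfies condition (a) of Theorem \ref{main}. So each is special and contained in $S^{\rm sp}$. By the same theorem, every special subvariety lies in $S^{\rm sp}$. \qed

\begin{cor}\label{relative}
Suppose that $\nu$ spans $V$ and that, on no finite \'etale cover, the projection of $\nu$ to a non-zero subvariation is isotrivial. If $V$ is not of abelian type, or if $\rk V>2\dim S$, then $S(\ve)$ is not Zariski dense for some $\ve>0$.
\end{cor}

\proof If $S$ were special, then $V_0=V'=0$ in \ref{special}. So $V=V''$ would be of abelian type and of rank at most $2\dim S$. \qed

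For a subvariety $S$ of an abelian scheme of relative dimension $g$, the numerical condition reads $\dim S<g$, as in \cite{DGH2}, Conjecture 1.2. For $\dim S=1$, the conclusion is that $S(\ve)$ is finite, as in \cite{Zh2}.

\medskip
\noindent{\bf Proof of Theorem \ref{gap}: } We use induction on $\dim\Scal$, the case of a point being trivial. Every $\Kbar$-point lifts to a finite \'etale cover, and this changes neither side of the inequality. So we may apply Theorem \ref{structure}. The form $\gamma_{V'}$ vanishes on the fibres of $q$. By Corollary \ref{descent}, there are $\ve>0$ and a dense open $\Ucal$ with
$$\hh(s)\geq h_{\omega'}(s)\geq\ve\,\hG(s^*V')\qquad(s\in\Ucal(\Kbar)).$$
By Lemma \ref{span}, the span of $s^*\nu$ lies in $s^*V'\oplus s^*V''$. The projection of $T_s$ to $s^*V''$ is zero, because $V''$ is of abelian type. So $T_s\subset s^*V'$, and hence $\hG(T_s)\leq\hG(s^*V')$. Finally, $\Scal\setminus\Ucal$ is a finite union of smooth locally closed subvarieties of smaller dimension, to which the induction hypothesis applies. \qed

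\noindent{\bf Proof of Theorem \ref{regulator}: } Again we may assume that the monodromy is as in \S 5. Let $q:\Scal\to Q$ be the period map of $\nu=(\nu_1,\dots,\nu_r)$, and let $a\in\R^r$ be a unit vector. We apply Proposition \ref{leaf} to $\nu$ and to
$$\phi:V^r_\R\to V_\R,\qquad(v_1,\dots,v_r)\mapsto\sum a_iv_i,$$
choosing $x$ such that $q$ is regular at $x$. The group $N$ acts diagonally on $V^r$, so $[N,V^r]=V_1^r$ for a subvariation $V_1\subset V$. As $V_{1,\R}\subset\phi(V''_\R)$, it is of abelian type, and hence $V_1=0$. Thus $V^r$ has finite monodromy on $Y^{\rm reg}$. By Lemma \ref{span}, $V''$ is of abelian type, so $V''=0$ as well. It follows that $N$ is trivial and that $q$ is constant on $Y$. Hence
$$\ker\eta_{a,x}\subset T_xY\subset\ker dq_x,$$
and $\omega_a$ has rank at least $\dim Q$ at $x$.

Let $\gamma:=\gamma_V+\sum\omega_{\nu_i}$. Both $\omega_a$ and $\gamma$ vanish on the fibres of $q$. Corollary \ref{descent} gives $h_{\omega_a}\geq\ve_ah_\gamma$ on a dense open subset $\Ucal_a$. For fixed $s$, the function $a\mapsto h_{\omega_a}(s)$ is a semipositive quadratic form of trace at most $h_\gamma(s)$. So
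$$h_{\omega_{a'}}^{1/2}\ \geq\ h_{\omega_a}^{1/2}-|a-a'|\,h_\gamma^{1/2}\ \geq\ \tfrac12\ve_a^{1/2}h_\gamma^{1/2}$$
on $\Ucal_a(\Kbar)$ whenever $|a-a'|<\frac12\ve_a^{1/2}$. Finitely many of these balls cover the unit sphere. We take for $\Ucal$ the intersection of the corresponding $\Ucal_a$, and use $h_\gamma(s)\geq\hG(s^*V)$. \qed

\begin{rem}\rm
The abelian part has to be removed in Theorem \ref{gap}. Let $\Scal$ be the total space of a non-isotrivial elliptic scheme with its tautological section. The division points of a non-torsion point have heights tending to $0$, while the Griffiths height of the span stays fixed.
\end{rem}

\begin{cor}\label{bounded degree}
For all $m,d\geq 1$, there is $c(m,d)>0$ with the following property. Let $K$ be a function field and let $X\subset\PP^m_\Kbar$ be a smooth projective variety of degree $\leq d$. Let $Z$ be a homologically trivial cycle on $X$ which is a difference of two effective cycles of degree $\leq d$, and let $T_Z$ be the transcendental part of its normal function. Then $\hh(Z)\geq c(m,d)\,\hG(T_Z)$.
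\end{cor}

\proof By stratifying Chow varieties, we find finitely many families of homologically trivial cycles over smooth complex varieties such that every pair $(X,Z)$ is the fibre over a $\Kbar$-point of one of them. We apply Theorem \ref{gap} to each family. \qed

\begin{art}\rm\label{GZ}
Let $g\geq 3$ and let $\mathcal M$ be a component of a fine moduli space of curves of genus $g$ with level structure. We choose the base divisor of the Ceresa and Gross--Schoen cycles proportional to the canonical class. Their normal functions are then proportional, and they take values in the primitive part $V$ of $\bigwedge^3H^1(2)$ (\cite{GZ1}, \S 3). This variation comes from a non-trivial irreducible representation of ${\rm Sp}_{2g}$, and it is not of abelian type. Let $\nu$ be the Ceresa normal function.

Let $\mathcal B\subset\mathcal M$ be the set of points at which the fibre of the Betti map has positive dimension. Gao and Zhang prove that $\mathcal B$ is Zariski closed. They also prove that there are $\ve_g>0$ and $C_g$ such that the arithmetic height of the Gross--Schoen cycle $\Delta$ satisfies
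\begin{equation}\label{arithmetic}
\langle\Delta,\Delta\rangle\geq\ve_g\,h_{\rm Fal}-C_g
\end{equation}
at all algebraic points outside $\mathcal B$ (\cite{GZ1}, Theorem 1.1, Remark 1.3 and Theorem 1.6).
\end{art}

\begin{cor}\label{Ceresa}
Let $\Gamma$ be a smooth projective curve of genus $g\geq 3$.
\begin{itemize}
\item[(a)] Let $\Gamma$ be defined over $\Kbar$, with monodromy Zariski dense in ${\rm Sp}_{2g}$. Then either its Ceresa normal function is torsion, or its height is at least $c(g)\,h_{\rm Fal}(\Gamma)$, where $c(g)>0$ depends only on $g$.
\item[(b)] Let $\Gamma$ be defined over $\overline\Q\subset\C$. If its Jacobian has Mumford--Tate group ${\rm GSp}_{2g}$ and the Abel--Jacobi image of its Ceresa cycle is not torsion, then \eqref{arithmetic} holds for $\Gamma$.
\end{itemize}
\end{cor}

\proof If a variation has no monodromy invariants, then every flat normal function in it is torsion. Indeed, $e$ is then the only invariant vector over $1$, and so it is rational.

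In (a), let $s\in\mathcal M(\Kbar)$ be a moduli point of $\Gamma$. Then $s^*V$ is simple, so either $s^*\nu$ is torsion or $T_s=s^*V$. The trace form of a non-trivial representation of $\mathfrak{sp}_{2g}$ is a positive multiple of that of the standard one. Hence $\hG(s^*V)$ is a fixed positive multiple of $h_{\rm Fal}(\Gamma)$, and (a) follows from Theorem \ref{gap}.

In (b), suppose that the moduli point lies on a component $Z$ of $\mathcal B$. At a general point of $Z$, the fibre of the Betti map has a component of positive dimension. This component lies in $\mathcal B$ and hence in $Z$. So $\dim Z>0$, and $\eta|_Z$ is not injective at a general point. On a resolution of $Z$, the generic Mumford--Tate group of $H^1$ is ${\rm GSp}_{2g}$, and the period map is generically finite by Torelli's theorem. By \ref{facts}(b) and (c), the monodromy is Zariski dense in ${\rm Sp}_{2g}$. Since $\nu$ is not torsion, it spans the simple variation $V$ there. In Theorem \ref{structure}, we thus have $V_0=V''=0$. We may choose $x$ general, and then $\ker\eta_x=\ker dq_x=0$. This contradiction shows that the moduli point lies outside $\mathcal B$. \qed

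\end{document}
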